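# Random walks in space time mixing environments at arbitrary disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a uniformly elliptic random walk, in an environment whose correlations decay like any stretched exponential in space and time, satisfies an almost sure invariance principle. This holds in every dimension and for any strength of the disorder. If mixing is assumed in time only, an exponential rate gives the averaged invariance principle, while a stretched exponential rate need not even give the law of large numbers.

## 1. The results

When the transition probabilities of a walk are random and decorrelate quickly in time, one expects the walk to diffuse, however strong the randomness. The difficulty is that the walk chooses where it goes. The part of the environment that it sees may therefore decorrelate much more slowly than a fixed part does. Earlier work deals with this in three ways.

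The first is to take the disorder weak. Bricmont and Kupiainen [BK] prove almost sure diffusion, by a renormalization group argument, for isotropic environments whose cumulants are small and decay exponentially at a large rate. Perturbative results for Markovian environments are in [DKL, ABF].

The second is to require mixing uniformly in the past, or in whatever the walk can observe of the past [CZ, AHR, RV, BV2]. For certain Markovian environments of this kind, an almost sure central limit theorem is known without smallness [DL, BV1].

The third is to use additional structure. In one dimension, Blondel, Hilário and Teixeira [BHT] derive the law of large numbers from a polynomial decay of covariances in time (see also [A]), and they leave the fluctuations as an open question. Averaged central limit theorems are known for the one-dimensional contact process [MV] and for environments with a "random Markov property" [ABBT]. The authors of [ABBT] ask whether one holds for the East model.

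In this paper we assume only ellipticity and decay of covariances, besides homogeneity and a tail bound on the jumps.

An environment is a family of stochastic matrices $p(t,x,y)$, with $t\in\mathbb Z$ and $x,y\in\mathbb Z^d$. Its law is $\mathcal P$, with expectation $\langle\cdot\rangle$. Given $p$, the walk $X$ starts at $X_0=0$ and jumps at time $t$ from $x$ to $y$ with probability $p(t,x,y)$. We write $E^p$ for its expectation and $P_{s,t}(x,y)$ for its transition probabilities from time $s$ to time $t$. The symbols $\mathbf P,\mathbf E$ include the average over $p$. Fix $0<\gamma\le1$ and $\lambda>0$.

**A.1.** *Homogeneity.* $\mathcal P$ is invariant under translations in space and time.

**A.2.** *Tails.* $\sum_z\langle p(0,0,z)\rangle e^{\lambda|z|^\gamma}<\infty$.

**A.3.** *Ellipticity.* There are $\kappa>0$ and a finite set $\mathcal R\subset\mathbb Z^d$, not contained in an affine hyperplane, such that $p(t,x,x+z)\ge\kappa$ for $z\in\mathcal R$. All possible jumps lie in $z_*+\Gamma$, where $z_*\in\mathcal R$ is fixed and $\Gamma$ is the group generated by $\mathcal R-\mathcal R$.

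The last condition is empty when $\Gamma=\mathbb Z^d$, and it holds for nearest neighbour walks.

Let $f$ depend only on the rows $p(t,x,\cdot)$ with $(t,x)$ in a finite set $A$. We let $\|f\|$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$ for the distance $\max_{(t,x)\in A}\sum_y|p(t,x,y)-p'(t,x,y)|$. Both are taken over environments obeying A.3.

**A.4.** *Mixing.* For some $C_0$, and all $f,g$ depending on finite sets $A,B\subset\mathbb Z^{d+1}$,
$$|\langle fg\rangle-\langle f\rangle\langle g\rangle|\le C_0(|A|+|B|)^{C_0}\,\|f\|\,\|g\|\,e^{-\lambda\,\mathrm{dist}(A,B)^\gamma}.\tag{1.1}$$

We say that $\mathcal P$ is *mixing in time* if (1.1) holds whenever $A$ lies entirely before $B$, with the time gap between them in place of the distance. This is implied by A.4.

Given $v\in\mathbb R^d$, let $X^N\in C([0,1],\mathbb R^d)$ be the piecewise linear path with $X^N(j/N)=(X_j-jv)/\sqrt N$. Let $\mathcal E^D$ be the expectation for Brownian motion with covariance matrix $D$.

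**Theorem 1.** *Assume A.1–A.4. There are $v\in\mathbb R^d$ and a positive definite $D$ such that, for $\mathcal P$-almost every $p$,*
$$\lim_{N\to\infty}E^pF(X^N)=\mathcal E^DF$$
*for all continuous, polynomially bounded $F$ on $C([0,1],\mathbb R^d)$. Moreover, there are $C,c_0>0$ such that, if $F$ is bounded by $1$ and $1$-Lipschitz,*
$$\big\langle|E^pF(X^N)-\mathcal E^DF|^2\big\rangle\le CN^{-c_0}.\tag{1.2}$$

The next two results describe what remains when only time mixing is assumed.

**Theorem 2.** *Assume A.1 and A.3, that all jumps lie in $\mathcal R$, and that $\mathcal P$ is mixing in time with $\gamma=1$.*

*(a) There are $v$ and a positive definite $D$ such that $X_N/N\to v$ almost surely, and $X^N$ converges in law under $\mathbf P$ to Brownian motion with covariance $D$.*

*(b) Suppose also that (1.1) holds whenever, for some $L$, the set $A\cup B$ lies in $L$ consecutive time slices and $\mathrm{dist}(A,B)\ge L^2$. Then all conclusions of Theorem 1 hold.*

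**Theorem 3.** *Let $d\ge2$ and $\gamma<1/3$. There is an environment satisfying A.1 and A.3, with all jumps in $\mathcal R=\{-2,\dots,2\}^d$, such that*
$$|\langle fg\rangle-\langle f\rangle\langle g\rangle|\le C(|A|+|B|)\,\sup|f|\,\sup|g|\;e^{-\rho^\gamma}$$
*for all bounded measurable $f,g$ depending on sets $A,B$ with time gap $\rho$, and yet $X_N/N$ does not converge in $\mathbf P$-probability.*

**Remark 1.** Compared with [BK], Theorem 1 requires no weak disorder, no isotropy and no large mixing rate, and it allows any stretched exponential decay. The hypothesis of [BK] is stated for cumulants and does not include ellipticity, so the two sets of assumptions are not formally nested. At strong disorder some ellipticity is needed, since the rows could otherwise be independent point masses.

**Remark 2.** Almost sure diffusion needs some spatial mixing. If the jump law is constant in space and independent in time, with a random drift, then $E^pX_N$ fluctuates on the scale $\sqrt N$. Theorem 3 shows that spatial mixing can matter even for the law of large numbers. In particular, the theorem of [BHT] does not extend to $d\ge2$, however large the polynomial exponent.

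**Remark 3.** We do not settle whether a high power law suffices in A.4, nor whether Theorem 2(a) holds for $1/3\le\gamma<1$.

**Example 1.** Take a stationary spin field on $\mathbb Z^{d+1}$ satisfying (1.1) with supremum norms, such as a high temperature or completely analytic Gibbs state. Let the rows of $p$ be a translation covariant function of the spins, depending exponentially weakly on distant ones. Approximating each row by a function of the spins within distance $\mathrm{dist}(A,B)/3$ gives A.4. Thus Theorem 1 covers elliptic Gibbsian environments as in [BK] at any coupling between the walk and the spins. It also covers deterministic environments with a Hölder symbolic coding by such a state. This is why we use Lipschitz norms.

**Example 2.** Take a stationary, translation invariant spin flip system with bounded finite range rates, a product invariant measure and a spectral gap. The East model at any density in $(0,1)$ is one [AD]. Let $p(t,x,x+\cdot)$ be a local function of the configuration at time $t$, supported and positive on $\mathcal R$. The gap gives mixing in time, and the finite speed of propagation gives the condition in Theorem 2(b). This answers the question of [ABBT] for uniformly elliptic discrete time walks.

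## 2. The renewal expansion

Suppose that during $r$ steps the walk makes a displacement fixed in advance. Its past and its future then depend on parts of the environment separated by a time gap $r$. Ellipticity forces this to happen with probability $\kappa^r$, which is the device of Comets and Zeitouni [CZ]. But one must wait a time $\kappa^{-r}$ to see it. The volume factor in (1.1) then overwhelms the decay, unless $\gamma=1$ and $\lambda$ is large.

Our first step shows that a well chosen displacement is far cheaper. Both propositions below hold under the hypotheses of Theorem 1 or of Theorem 2.

**Proposition 1.** *There are deterministic $z_r\in\mathbb Z^d$, with $|z_r|\le r^2$, and $h(r)=o(r^{\gamma^2})$, such that for every $K$*
$$\mathcal P\big(P_{0,r}(0,z_r)<e^{-h(r)}\big)=O(r^{-K}).$$

We then subtract from the $r$-step transition matrix a small multiple of the shift by $z_r$, and expand in the first occurrence of this shift. This resembles Nummelin's splitting [N]. However, we subtract everywhere, even where the remainder becomes negative, so that the shift carries no information about the environment.

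To state the outcome we need some conventions. Given a horizon $N$, a quantity is *negligible* if it is $O(N^{-K})$ for every $K$. We write $U\approx U'$ if $\mathbf E|U-U'|$ is negligible. Put
$$\ell=\lceil(\log N)^{2/\gamma}\rceil,\qquad \xi_t=X_{t+1}-X_t .$$
Summing over the site of the first long jump, A.2 gives, for $s\ge1$,
$$\mathbf P\big(\max_{t<3N}|\xi_t|>s\big)\le CN(Ns)^de^{-\lambda s^\gamma}.\tag{2.1}$$

The *truncated* environment replaces every jump longer than $\ell$ by $z_*$. By (2.1), this changes the averaged law of the first $3N$ steps negligibly. Truncation is a $1$-Lipschitz map of each row, so it preserves homogeneity, ellipticity and mixing. After truncation, let $f$ be the expectation, given $p$, of a function of $n$ steps that is bounded by $1$. Then $\|f\|\le n+1$, and $f$ depends on at most $n(2n\ell+1)^d$ sites.

We attach a *label* $\sigma_t\in\mathcal R\cup\{*\}$ to each step. For each $z\in\mathcal R$, with probability $\kappa$ we have $\sigma_t=\xi_t=z$. Otherwise $\sigma_t=*$ and $\xi_t$ is drawn from the remaining mass. Each label is independent of the environment and of all earlier steps. Put $\zeta_t=(\sigma_t,\xi_t)$.

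Let $\tilde X$ be a second labelled walk, independent of $X$ given $p$. Let $\mathcal G_t$ be generated by the labelled steps of both walks before time $t$. For functions $g,\tilde g$ of $L$ labelled steps, write $g_s=g(\zeta_s,\dots,\zeta_{s+L-1})$ and $\tilde g_s=\tilde g(\tilde\zeta_s,\dots,\tilde\zeta_{s+L-1})$.

**Proposition 2.** *There is a stationary law $\mathbf Q$ on sequences of labelled steps with the following property. Fix $\epsilon>0$. Uniformly in $t,n,L\le N$ with $n\ge\exp(\epsilon(\log N)^\gamma)$, and in $|g|,|\tilde g|\le1$,*
$$\mathbf E[g_{t+n}\mid\mathcal G_t]\approx\mathbf Qg.\tag{2.2}$$
*In the setting of Theorem 1 or Theorem 2(b), if $n\le L$, then also*
$$\mathbf E[g_{t+n}\,\tilde g_{t+n}\mid\mathcal G_t]\approx\mathbf Qg\;\mathbf Q\tilde g\quad\text{on }\{|X_t-\tilde X_t|\ge L^3\}.\tag{2.3}$$
*Both statements hold with or without truncation.*

**Remark on constants.** The letters $c,C$ denote positive constants that may depend on $\mathcal P$ and may change from line to line. They never depend on the horizon, which is always taken large.

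## 3. Steering

In this section we assume A.1–A.4, take $r$ as the horizon and truncate the environment. We write $a\lesssim b$ for $a\le\ell^Cb$.

Given $p$, draw independently at each site $(t,x)$ an *arrow*, that is, a jump with law $p(t,x,x+\cdot)$. A *free* path follows the arrows. The free path from the origin is $X$. More generally, we allow a path to replace some of its steps by *forced* steps in $\mathcal R$, and we call their number its *cost*. A *pause* consists of $\ell$ forced steps $z_*$.

A *strategy* of duration $T$ selects a path $Z$ from the origin. It may use independent coins and all arrows at times in $[0,T)$ within distance $T\ell$ of the origin. In particular it may look ahead.

Consider two events determined by separate coins and by the arrows in two sets of at most $r^C$ sites, at distance at least $\ell$. They are independent given $p$, and their conditional probabilities have norms at most $r^C$. By (1.1),
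$$\mathbf P(E\cap E')-\mathbf P(E)\mathbf P(E')\ \text{ is negligible.}\tag{3.1}$$

**Restart principle.** Consider a procedure with at most $r^C$ stages, in a box of size $r^C$, with a state taking at most $r^C$ values. Suppose that each stage begins with a pause. Suppose also that its starting time, its starting point and the current state are determined by earlier arrows and coins. Finally, let the next state be a function of the current state, of new coins, and of the arrows after the pause as seen from the starting point.

Then the law of the state at any stage is negligibly close, in total variation, to its law when every stage uses an independent copy of the arrows. To see this, sum (3.1) over the starting time, the starting point and the two states, use A.1, and induct on the stage.

For $1\le t\le r$, put $v_t=\mathbf EX_t/t$ and define a norm on $\mathbb R^d$ by
$$s_t(\theta)=|\theta|+\max_{u\le t}\big(\mathbf E|\theta\cdot(X_u-uv_t)|^2\big)^{1/2}.$$
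For the rest of the section $\theta$ is a unit vector and $s_t=s_t(\theta)$, so that $1\le s_t\le3t\ell$. We do not know the size of $s_t$. We will show that cheap strategies fluctuate by about $s_t$ at most, and that they can shift the mean by about $s_t$.

**Lemma 1.** *There is $\Lambda\lesssim1$ such that, outside a negligible event, every path from the origin of duration $T\le r^2$ and cost $H$ satisfies*
$$\max_{u\le T}|\theta\cdot(Z_u-uv_t)|\le\Lambda(1+H+T/t)\,s_t .$$
*Consequently,*
$$s_t\lesssim(t/u)\,s_u\qquad(1\le u\le t).\tag{3.2}$$

**Proof.** Let $V=(2\ell^2+1)^d$. Given $X_u$, there are at most $V$ possible values of $X_{u+\ell}$. Let $E$ be determined by the path up to time $u$, and let $B$ concern at most $t$ steps of a free path. Summing (3.1) gives
$$\mathbf P(E,\ B\text{ occurs from time }u+\ell)\le V\,\mathbf P(E)\mathbf P(B)+\text{negligible}.\tag{3.3}$$
Summing over $u$ extends this to stopping times bounded by $t$.

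Put $W_u=\theta\cdot(X_u-uv_t)$ and $a=4Vs_t\ge2\ell^2$. The steps of $W$ are at most $2\ell$. Let $\tau_1$ be the first time at which $|W_u|>3a$. If $\tau_1\le t$, then either $|W_t|>a$, or else $\tau_1+\ell\le t$ and $|W_t-W_{\tau_1+\ell}|>a$. By (3.3) and Chebyshev's inequality,
$$\mathbf P(\tau_1\le t)\le(1+V)s_t^2/a^2+\text{negligible}\le1/(4V).$$

Let $\tau_{j+1}$ be the first time after $\tau_j+\ell$ at which $W$ differs from $W_{\tau_j+\ell}$ by more than $3a$. By (3.3), $\mathbf P(\tau_{j+1}\le t)\le\frac14\mathbf P(\tau_j\le t)+\text{negligible}$. Also $|W|\le5aj$ up to time $\tau_j+\ell$. Hence $\max_{u\le t}|W_u|\le5a\ell$ outside a negligible event.

By a union bound, the same holds for the free paths from all sites in a box of size $r^3$. Now cut $Z$ into its forced steps and free pieces of duration at most $t$. This proves the first claim.

Apply that claim at scale $u$ to the free path of duration $t$. Taking the mean gives $t|\theta\cdot(v_t-v_u)|\lesssim(t/u)s_u$. Taking second moments then gives (3.2). ∎

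**Lemma 2.** *For each $t\le r$ there is a strategy of duration $T\le t+\ell$ and cost at most $\ell$, whose forced steps are chosen by coins alone, with $\mathrm{Var}(\theta\cdot Z_T)\ge cs_t^2$.*

We call this strategy the *test of scale $t$*.

**Proof.** If $s_t\le4$, make one forced step, uniform in $\mathcal R$. If $\mathrm{Var}(\theta\cdot X_u)\ge s_t^2/16$ for some $u\le t$, follow the free path for time $u$.

In the remaining case let $m(u)=\mathbf E\,\theta\cdot(X_u-uv_t)$. Then $m(t)=0$ and $\mu=\max_{u\le t}|m(u)|\ge s_t/2$. We claim that, for some $u_1+u_2\le t$,
$$|m(u_1+u_2)-m(u_1)-m(u_2)|\ge\mu/3 .$$
Let $u$ attain the maximum. If $u\le t/2$, the pair $(u,u)$ works. Otherwise either $(u,t-u)$ works, or $|m(t-u)|\ge2\mu/3$, and then $(t-u,t-u)$ works.

Now toss a fair coin. Either run freely for time $u_1+u_2$ and then pause, or run freely for $u_1$, pause, and run freely for $u_2$. By the restart principle, the two conditional means of $\theta\cdot Z_T$ differ by at least $\mu/4$. ∎

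By Lemma 1 there is $\Lambda_1$, with $\ell^2\le\Lambda_1\lesssim1$, such that the test of scale $u$ satisfies, outside a negligible event,
$$|\theta\cdot(Z_j-jv_u)|\le\Lambda_1s_u\quad\text{at all its times }j.\tag{3.4}$$

The next lemma is the only point in the proof of Proposition 1 that uses mixing in space.

**Lemma 3.** *There are integers $H,\Lambda_2\lesssim1$ with the following property. For all $t\le r$ and all unit $\theta$, there are strategies $Z^\pm$ of duration $T=\Lambda_2t$ and cost at most $H$ with*
$$\mathbf E\,\theta\cdot(Z^+_T-Z^-_T)\ge s_t(\theta)/2 .$$

**Proof.** We make repeated attempts to separate two paths, and pay only for the attempt that succeeds.

*One trial.* Two paths start at the current position of $X$. Let $Y$ be the component along $\theta$ of their difference, and put $y_0=12\ell\Lambda_1\ge4\Lambda_1s_1$. Choose $z,z'\in\mathcal R$ with $\theta\cdot(z-z')\ge c$. The paths first make $\lesssim1$ forced steps, $z$ and $z'$ respectively, which brings $Y$ to a value $Y_0\in[2y_0,3y_0]$.

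The trial succeeds as soon as $Y\ge s_t$, and fails as soon as $Y<y_0$. Until then it proceeds in *rounds*. In a round, let $u$ be the largest integer $u\le t$ with $4\Lambda_1s_u\le Y$. Both paths pause, and then perform the test of scale $u$ with independent coins.

We have $1\le u<t$. By maximality and (3.2),
$$Y<4\Lambda_1s_{u+1}\lesssim s_u,\qquad u\lesssim ts_u/s_t\le tY/s_t .\tag{3.5}$$

The two strips defined by (3.4) have half-width at most $Y/4$. Their distance in $\mathbb Z^{d+1}$ is therefore at least $Y/(4\ell)\ge\ell$. The event that a test stays in its strip and has a given displacement depends only on its coins and on the arrows in that strip.

By (3.1) and the restart principle, we may therefore compute, with negligible error, as if each round were fresh and its two tests were independent copies conditioned on (3.4). The state here records the time, the difference of the paths, and the numbers of trials and rounds.

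In this ideal process the increment $\delta Y$ of a round is symmetric, and $|\delta Y|\le Y/2$. By Lemma 2 and (3.5), its variance is at least $\ell^{-C}Y^2$. Thus $Y$ is a martingale, while each round multiplies $\sqrt Y$, in conditional mean, by at most $1-\ell^{-C}$. It follows that, for some $k_0\lesssim1$, the probability of needing more than $k_0$ rounds is negligible. We abandon a trial that is unfinished after $k_0$ rounds.

If $Y_0\ge s_t$, the trial succeeds at once. Otherwise $Y$ never exceeds $3s_t/2$, and optional stopping gives
$$2y_0\le y_0+\tfrac32s_t\,\mathbf P(\text{success})+\text{negligible}.$$
In either case the trial succeeds with probability at least $1/s_t$.

By (3.5), a round lasts $\lesssim tY/s_t$ steps. There are at most $k_0$ rounds, and the stopped martingale has mean $Y_0\lesssim1$. Since also $1\lesssim t/s_t$, the expected duration of a trial is $\lesssim t/s_t$.

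*The strategies.* Run up to $\lceil2s_t\rceil$ trials in succession. One succeeds with probability at least $1-e^{-2}$, and their expected total duration is $\lesssim t$. So, for a suitable $\Lambda_2\lesssim1$, a success occurs by time $T-\ell$ with probability at least $2/3$. We stop the procedure before it would overrun that time.

In case of success, $Z^\pm$ follow $X$ until the successful trial, then follow its two paths, then pause, and then run freely until $T$. Otherwise $Z^\pm=X$. The cost is $\lesssim1$. In the ideal process the two final free pieces have the same mean displacement, by A.1, so the mean separation is at least $2s_t/3$. The true mean differs negligibly. ∎

## 4. Proof of Proposition 1

**The case of Theorem 1.** We keep the setting of Section 3, and steer a path to a deterministic point by correcting its position on shorter and shorter time scales.

By John's theorem there is a Euclidean norm $|\cdot|_t$ on $\mathbb R^d$ whose dual norm lies between $s_t/\sqrt d$ and $s_t$. By (3.2) and the bound $s_1(\theta)\le3\ell|\theta|$,
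$$|x|_{t}\lesssim|x|_{2t},\qquad|x|\lesssim|x|_1 .\tag{4.1}$$

Consider the means $\mathbf EZ_T$ of all strategies of duration $T=\Lambda_2t$ and cost at most $H$. They form a bounded convex set, because strategies can be mixed by a coin. By Lemma 3, its width in the norm $|\cdot|_t$ is at least $1/2$ in every direction. By John's theorem again, it contains a closed ball of radius $\rho=\rho(d)\in(0,1)$, centred at some $m_t$.

Apply Lemma 1 in $d$ directions orthonormal for the dual norm. It gives $1\le\Lambda_3\lesssim1$ such that each of these strategies satisfies $|Z_T-m_t|_t\le\Lambda_3$ outside a negligible event.

Let $w$ be the current position minus a deterministic reference point. A *move of scale $t$* is a pause followed by a strategy with mean $m_t-\rho w/|w|_t$, or mean $m_t$ if $w=0$. The reference point advances by $\ell z_*+m_t$.

By the restart principle we may assume, with negligible error, that each move is fresh and conditioned on $|Z_T-m_t|_t\le\Lambda_3$. The new error $w'$ satisfies
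$$|w'|_t\le|w|_t+\frac{(w,\,w'-w)_t}{|w|_t}+\frac{\Lambda_3^2}{2|w|_t}.$$
So $|w|_t$ changes by at most $\Lambda_3$, and it decreases in mean by at least $\rho/2$ when $|w|_t\ge2\Lambda_3^2/\rho$. With $\beta=\rho/(4\Lambda_3^2)$, we get in all cases
$$\mathbf E\big[e^{\beta|w'|_t}\mid w\big]\le(1-\beta\rho/4)\,e^{\beta|w|_t}+5 .$$
Starting from an error $w_0$, any number of moves between $4|w_0|_t/\rho$ and $r$ therefore leaves an error at most $\ell/\beta\lesssim1$, outside a negligible event. This final bound does not depend on $w_0$.

Now choose $k_1\lesssim1$ so large that $k_1$ moves of scale $t$ suffice in both of the following situations:

- the error is the one left by the moves of scale $2t$, which is controlled by (4.1);
- the error is that of a free path shorter than one move, measured from the line of slope $v_t$, which is controlled by Lemma 1.

Let $t_0$ be the largest power of two with $2t_0k_1(\Lambda_2+\ell)\le r/2$. Then $r/t_0\lesssim1$. Reserve the last $q|\mathcal R|$ steps of $[0,r]$, where $q\lesssim1$ is chosen below. Before them, perform $k_1$ moves at each of the scales $t_0,t_0/2,\dots,1$. Fill the time left at the beginning with a free piece shorter than one move of scale $t_0$, followed by additional moves of that scale.

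By (4.1), outside a negligible event the path arrives at $y-g$. Here $y$ is a deterministic point of the appropriate coset of $\Gamma$, and $g\in\Gamma$ has $|g|\lesssim1$. Such a $g$ is a sum of at most $C|g|$ elements of $\mathcal R-\mathcal R$, and we choose $q$ larger than this bound.

Take a list containing $q$ copies of each element of $\mathcal R$, and change at most $q$ entries so as to add $g$ to its sum. These forced steps lead to the deterministic point $z_r=y+q\sum_{z\in\mathcal R}z$. Clearly $|z_r|\le r\ell$.

Thus, outside a negligible event, some path of cost at most $H'\lesssim1$ joins $(0,0)$ to $(r,z_r)$. Outside a negligible set of environments, this has conditional probability at least $1/2$.

Write $\hat P$ for the truncated transition probabilities. The matrix of a forced step is entrywise at most $\kappa^{-1}$ times the one-step transition matrix. Summing over the times and values of the forced steps gives
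$$\tfrac12\le(Cr)^{H'}\hat P_{0,r}(0,z_r).$$

Finally, by A.2 and outside a negligible event, truncation moves a mass at most $1/r$ in every relevant row. Then $\hat P_{0,r}(0,z_r)\le(1+\frac1{\kappa r})^rP_{0,r}(0,z_r)$. The proposition follows with $h(r)=(\log r)^C$.

**The case of Theorem 2.** Here we use subadditivity, as in the proof of quenched large deviation principles [CDRRS]. Fix $b>|\mathcal R|$, and let $\mathcal Y$ be the finite set of sums of $b$ elements of $\mathcal R$.

For $y\in\mathcal Y$, the shift by $(b,y)$ is ergodic, by mixing in time. By Kingman's theorem, $s^{-1}\log P_{0,bs}(0,sy)$ converges almost surely and in mean to a constant $\phi(y)$.

Any path of $(b-|\mathcal R|)s$ steps can be continued by $|\mathcal R|s$ steps so that each element of $\mathcal R$ is used a multiple of $s$ times. Hence
$$\sum_{y\in\mathcal Y}P_{0,bs}(0,sy)\ge\kappa^{|\mathcal R|s},$$
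and $\phi(y)\ge|\mathcal R|\log\kappa$ for some $y$. Given $\delta>0$, take $b$ and then $s$ large. With $r_0=bs$ and $z_0=sy$, the variables
$$U_i=\log P_{ir_0,(i+1)r_0}\big(iz_0,(i+1)z_0\big)$$
have mean at least $-\delta r_0$. They are bounded and Lipschitz, by A.3.

Expand the $2q$-th moment of $\sum_{i<k}(U_i-\langle U_i\rangle)$. A term in which one index is farther than $\sqrt k$ from all the others is $O(e^{-c\sqrt k})$, by two applications of mixing in time. There are $O(k^{3q/2})$ other terms. Hence
$$\mathcal P\Big(\sum_{i<k}U_i<-2\delta r_0k\Big)=O(k^{-q/2})\quad\text{for every }q.$$
Take $k=\lfloor r/r_0\rfloor$ and complete the path by steps $z_*$. This gives the required bound with $h(r)=3\delta r$. Letting $\delta\to0$ sufficiently slowly with $r$ finishes the proof. ∎

## 5. Proof of Proposition 2

We may assume $h(r)\ge\log r$. Since $h(r)=o(r^{\gamma^2})$, we can choose $r=r(N)$ with
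$$r^\gamma/\log N\to\infty,\qquad h(r)=o\big((\log N)^\gamma\big).$$
Then $\ell\le r^2$. Choose a multiple $m$ of $16$ with $\log N\ll m\log r\ll r^\gamma$, and put $\eta=e^{-2h(r)}/16$. Note that $\eta m\le1$.

Fix $K$, and let $k$ be the least multiple of $m$ with $\eta k\ge2K\log N$. Then $kr\le n/2$ for large $N$.

Work in the truncated environment, and write $P_j=P_{t+jr,\,t+(j+1)r}$. Call $(j,x)$ *bad* if $P_j(x,x+z_r)<\sqrt\eta$.

**Lemma 4.** *Outside a negligible event, the following holds. Consider any sequence $(j,x_j)$, over $m$ consecutive indices in $[0,k)$, with $|x_j|\le N^2$ and $|x_{j+1}-x_j|\le r^3$. Then fewer than $m/8$ of its points are bad.*

We prove this at the end of the section.

Let $S$ be the matrix that shifts both coordinates of $\mathbf x=(x,\tilde x)$ by $z_r$, and write
$$P_j\otimes P_j=\eta S+R_j .$$
Every row of $R_j$ has sum $1-\eta$. Its absolute sum is $1-\eta$ if neither $(j,x)$ nor $(j,\tilde x)$ is bad, and it is at most $1+\eta$ in any case. This gives two bounds.

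- The absolute row sums of $R_0\cdots R_j$, for $j<k$, are always at most $e^{\eta k}\le eN^{2K}$.
- Outside the exceptional event of Lemma 4, at least three quarters of the points on any trajectory of the pair have no bad coordinate. The absolute row sums of $R_0\cdots R_{k-1}$, from possible values of $(X_t,\tilde X_t)$, are then at most $e^{-\eta k/2}\le N^{-K}$.

Let $f$ be $\mathcal G_t$-measurable with $|f|\le1$. Define row vectors
$$a(\mathbf x)=E^p\big[f;\,(X_t,\tilde X_t)=\mathbf x\big],\qquad a_j=aR_0\cdots R_{j-1}S .$$
Let $G_j(x)$ be the expectation of $g_{t+n}$, given $p$, for a walk that is at $x$ at time $t+(j+1)r$. Define $\tilde G_j$ likewise. Expanding in the first factor $\eta S$, and using the two bounds for the term without one, we obtain
$$\mathbf E[f\,g_{t+n}\tilde g_{t+n}]=\eta\sum_{j<k}\sum_{\mathbf x}\big\langle a_j(\mathbf x)\,G_j(x)\tilde G_j(\tilde x)\big\rangle+O(N^{-K}).\tag{5.1}$$

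Now $a_j$ depends on times before $t+jr$, while $G_j$ and $\tilde G_j$ depend on times from $t+(j+1)r$ on. The norms, the numbers of sites and the number of terms are all at most $N^{2K+C}$, whereas $e^{-\lambda r^\gamma}$ is negligible. So we may replace the bracket in (5.1) by $\langle a_j(\mathbf x)\rangle\langle G_j(x)\tilde G_j(\tilde x)\rangle$. Moreover,
$$\sum_{\mathbf x}\langle a_j(\mathbf x)\rangle=(1-\eta)^j\,\mathbf Ef,\qquad\langle G_j(x)\rangle=\mathbf E\,g_{n-(j+1)r}.\tag{5.2}$$

First take $\tilde g=1$. Then $\mathbf E[fg_{t+n}]=\alpha\,\mathbf Ef+O(N^{-K})$, where $\alpha$ depends neither on $f$ nor on $t$. We identify $\alpha$ by taking $f=1$ and $t=0$. As $K$ is arbitrary,
$$\mathbf E[fg_{t+n}]\approx\mathbf Ef\;\mathbf Eg_n .\tag{5.3}$$
By (2.1) this also holds without truncation.

Take $f=1$ and $n=N$ in (5.3). The laws of $L\le N$ consecutive steps, starting anywhere in $[N,2N]$, are negligibly close in total variation. Summing over dyadic horizons, these laws converge to those of a stationary sequence $\mathbf Q$, and $\mathbf Eg_N\approx\mathbf Qg$. Taking $t=N-n$ in (5.3) gives $\mathbf Eg_n\approx\mathbf Qg$. Since (5.3) is uniform in $f$, (2.2) follows.

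For (2.3), let $f$ vanish unless $|X_t-\tilde X_t|\ge L^3$. In every term that contributes to (5.1), $G_j(x)$ and $\tilde G_j(\tilde x)$ depend on sets lying in $2L$ time slices. These sets are at distance at least $L^3-6L\ell\ge(2L)^2$. Since $L$ exceeds every power of $\log N$, the mean of the product factorizes up to a negligible error.

By (5.2), and by (2.2) with $\epsilon/2$, the two factors are $\approx\mathbf Qg$ and $\approx\mathbf Q\tilde g$. Finally $\eta\sum_{j<k}(1-\eta)^j=1+O(N^{-K})$. This proves (2.3). ∎

**Proof of Lemma 4.** Let $\psi(j,x)$ be the piecewise linear function of $P_j(x,x+z_r)$ that equals $1$ below $\sqrt\eta$ and $0$ above $2\sqrt\eta=e^{-h(r)}/2$. Proposition 1 applies to the untruncated matrix, and the truncation error is controlled by (2.1) and Markov's inequality. Hence $\langle\psi\rangle\le r^{-16(4d+1)}$.

Among $m/8$ bad points there are $m/16$ whose indices have the same parity. The corresponding functions $\psi$ are separated by time gaps of at least $r$, and any product of them has norm at most $N$. The mean of their product is thus at most $r^{-(4d+1)m}+N^Ce^{-\lambda r^\gamma}$.

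There are at most $N^C2^m(3r^3)^{dm}\le N^Cr^{4dm}$ choices for the sequence and the indices. The total probability is at most
$$N^C\big(r^{-m}+r^{4dm}e^{-\lambda r^\gamma}\big),$$
which is negligible by the choice of $m$. ∎

## 6. Proof of Theorems 1 and 2

By (2.1) and (2.2), $\mathbf Q(|\xi_0|>\ell)$ is negligible. Hence $\xi_0$ has all moments under $\mathbf Q$. By cutting off long steps, Proposition 2 extends to functions bounded by a fixed polynomial in $N$ and in the lengths of the steps.

Applied with $t=N$, the proposition also gives decay of correlations under $\mathbf Q$. In particular $\mathrm{Cov}_{\mathbf Q}(\xi_0,\xi_s)$ decays faster than any power of $s$. Set
$$v=\mathbf Q\xi_0,\qquad D=\sum_{s\in\mathbb Z}\mathrm{Cov}_{\mathbf Q}(\xi_0,\xi_s).$$
A sum of $L$ consecutive steps then has covariance $LD+O(1)$ under $\mathbf Q$.

The next lemma shows that part of this variance comes from the labels, which the two walks do not share.

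**Lemma 5.** *Fix a unit vector $\theta$. For large $L$ there is a function $W$ of $\sigma_0,\dots,\sigma_{L-1}$ with*
$$\mathbf QW=0,\qquad|W|\le CL,\qquad\mathbf QW^2\le CL,\qquad\mathbf Q\Big[W\sum_{s<L}\theta\cdot\xi_s\Big]\ge cL .$$
*In particular $\theta\cdot D\theta>0$, by the Schwarz inequality.*

**Proof.** Choose $z,z'\in\mathcal R$ with $\theta\cdot(z-z')>0$, and put
$$w=\kappa^{-q}\,(1_{\sigma_0=z}-1_{\sigma_0=z'})\,1_{\sigma_1=\dots=\sigma_{q-1}=z},\qquad\chi_q=\sum_{s\in\mathbb Z}\mathbf Q[w\xi_s].$$
The variable $w$ has mean zero, and the terms with $s<0$ vanish. We claim that $\chi_q\to z-z'$ as $q\to\infty$.

Take $N=\lceil\kappa^{-q}\rceil$ and $n=\lceil\exp(\epsilon(\log N)^\gamma)\rceil$, with $\epsilon$ small. For $s\ge2n$, apply Proposition 2 with horizon $\max(N,2s)$. It shows that the sum of these terms is negligible.

The remaining sum is $\approx\mathbf E[w_n(X_{3n}-X_n)]$, where $w_n$ is $w$ shifted by $n$. In the truncated environment this equals
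$$z-z'+\sum_x\Big\langle P_{0,n}(0,x)\big[\mu(x+qz)-\mu(x+z'+(q-1)z)\big]\Big\rangle .$$
Here $\mu(y)$ is the mean displacement, given $p$, from $(n+q,y)$ until time $3n$. By A.1 and mixing in time, the sum over $x$ is $O(n^Ce^{-\lambda q^\gamma})$. Since $\log n\le C\epsilon q^\gamma$, it tends to zero if $\epsilon$ is small. This proves the claim.

Fix $q$ with $\theta\cdot\chi_q>0$, and let $W=\sum_{j<\lfloor L/q\rfloor}w_{jq}$. Its terms are independent, centred and bounded. The last expectation in the lemma equals $(L/q)\,\theta\cdot\chi_q+O(1)$. ∎

We now follow the idea of Bolthausen and Sznitman [BS], and deduce the almost sure statement from the averaged behaviour of two walks.

*A martingale.* Truncate at horizon $N$. Put $n=\lceil N^{1/100}\rceil$, $L=n^4$ and $k=\lfloor N/L\rfloor$, and write $\mathbf E_j=\mathbf E[\,\cdot\mid\mathcal G_{jL}]$. Let
$$B_j=X_{(j+1)L}-X_{jL}-Lv,$$
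and let $B'_j$ be the centred contribution of the last $L-n$ steps of this block. Define martingale differences
$$\Delta_j=(\mathbf E_{j+1}-\mathbf E_j)(B_j+B_{j+1}),\qquad|\Delta_j|\le8L\ell .$$

By (2.2), $\mathbf E_jB'_j\approx0$ and $\mathbf E_jB_{j+1}\approx0$. Thus $\Delta_j\approx B_j+\mathbf E_{j+1}B_{j+1}-\mathbf E_jB_j$. Also $|B_j-B'_j|\le2n\ell$. Hence, outside a negligible event,
$$|\Delta_j-B_j'|\le Cn\ell,\qquad\Big|\sum_{i<j}\Delta_i-(X_{jL}-jLv)\Big|\le Cn\ell .\tag{6.1}$$

Define $\tilde B_j'$ and $\tilde\Delta_j$ in the same way from $\tilde X$, and let $A_j=\{|X_{jL}-\tilde X_{jL}|<L^3\}$. Apply Proposition 2 to $B_j'$ and $\tilde B_j'$, and use (6.1) and the Schwarz inequality. Outside a negligible event,
$$\mathbf E_j\,\Delta_j\otimes\Delta_j=LD+O(L\ell/n),\tag{6.2}$$
$$|\mathbf E_j\,\Delta_j\otimes\tilde\Delta_j|\le CL\ell/n+CL\,1_{A_j}.\tag{6.3}$$
In the setting of Theorem 2, only (6.3) requires the hypothesis in part (b).

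*Encounters.* Fix a unit vector $\theta$, and put $y_j=\theta\cdot(\Delta_j-\tilde\Delta_j)$ and $M_j=\sum_{i<j}y_i$. Form $W$ of Lemma 5 from the last $L-n$ labels of $X$ in block $j$. These labels are independent of $\mathcal G_{jL}$ and $\tilde X$, so $\mathbf E_j[W\tilde B_j']=0$. By (2.2) and (6.1), outside a negligible event,
$$\mathbf E_j[Wy_j]\ge cL-C\sqrt L\,n\ell\ge cL/2,\qquad\text{and hence}\qquad\mathbf E_j\,y_j^2\ge c'L .$$

The function $\Phi(y)=(L^6+y^2)^{1/2}$ is convex and $1$-Lipschitz, and $\Phi''\ge cL^{-3}$ on $[-3L^3,3L^3]$. So $\mathbf E_j\Phi(M_{j+1})-\Phi(M_j)$ is always nonnegative. On $A_j$ it is at least $cL^{-2}$, outside a negligible event. Since $\mathbf E|M_k|\le C\sqrt N$ by (6.2),
$$\sum_{j<k}\mathbf P(A_j)\le CL^2\sqrt N .$$
Therefore the martingale differences $V_j=(\Delta_j,\tilde\Delta_j)/\sqrt N$ satisfy
$$\sum_{j<k}\mathbf E\Big|\mathbf E_jV_j\otimes V_j-\frac LN(D\oplus D)\Big|+\sum_{j<k}\mathbf E|V_j|^3\le CN^{-1/200}.\tag{6.4}$$

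*Moments.* For $q\ge2$, Burkholder's inequality [HH, Theorem 2.11] states that
$$\mathbf E\max_j\Big|\sum_{i\le j}\Delta_i\Big|^q\le C_q\,\mathbf E\Big(\sum_i\mathbf E_i|\Delta_i|^2\Big)^{q/2}+C_q\,\mathbf E\max_i|\Delta_i|^q .$$
Over any $s$ consecutive blocks, (6.2) bounds the right side by
$$C_q\big((sL)^{q/2}+(L\ell)^q\big).\tag{6.5}$$
Together with (6.1) and (2.1), this gives for the untruncated walk
$$\sup_N\mathbf E\|X^N\|_\infty^q<\infty\quad\text{for every }q.\tag{6.6}$$
Taking $q=4$ and using the Borel–Cantelli lemma, $X_N/N\to v$ almost surely.

*Convergence of the pair.* Let $\Psi$ be a function of two paths that is bounded by $1$ and $1$-Lipschitz. Divide the blocks into $J=\lceil N^{1/1000}\rceil$ consecutive groups of nearly equal size. By (6.1), and (6.5) with $q=4$, the polygon whose increments are the group sums of the $V_j$ is at mean distance $O(J^{-1/4})$ from $(X^N,\tilde X^N)$. The corresponding bound holds for Brownian motion.

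Regard $\Psi$ as a function of these $J$ increments, and mollify it in each of them at scale $J^{-2}$. This changes it by $O(1/J)$. The derivatives of order at most three in any one increment are then $O(J^4)$.

Following Lindeberg, replace the $V_j$ one at a time, starting from the last, by independent centred Gaussian vectors with covariance $(L/N)(D\oplus D)$. In the Taylor expansion at step $j$, the derivatives depend only on $\mathcal G_{jL}$ and on independent Gaussians. The first order terms therefore vanish, and by (6.4) the others add up to $O(J^4N^{-1/200})$. Hence, with $c_0=1/4000$,
$$\big|\mathbf E\,\Psi(X^N,\tilde X^N)-(\mathcal E^D\otimes\mathcal E^D)\Psi\big|\le CN^{-c_0}.\tag{6.7}$$
By (2.1) the truncation may be removed. The same argument for one walk uses (6.2) but not (6.3), and it proves Theorem 2(a).

*Almost sure convergence.* Apply (6.7) to a constant multiple of $(F-\mathcal E^DF)\otimes(F-\mathcal E^DF)$. This gives (1.2).

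Let $N_i=i^b$, with an integer $b>4/c_0$. Apply (1.2) and the Borel–Cantelli lemma to a countable convergence determining family of bounded Lipschitz functions. For almost every $p$, the law of $X^{N_i}$ given $p$ then converges weakly to Brownian motion.

For an integer $q\ge1$, let $F_N=\min(\|\cdot\|_\infty^q,N^{c_0/4})$. By (1.2) and (6.6),
$$\big\langle|E^pF_N(X^N)-\mathcal E^DF_N|\big\rangle+\mathbf E\big[\|X^N\|_\infty^q-F_N(X^N)\big]\le C_qN^{-c_0/4}.$$
This is summable along $N_i$. So almost surely $\sup_iE^p\|X^{N_i}\|_\infty^q<\infty$ for every $q$.

For $N_{i-1}<N\le N_i$ we have $X^N(t)=\sqrt{N_i/N}\,X^{N_i}(tN/N_i)$, and $N/N_i\to1$. Weak convergence and the moment bounds therefore extend to all $N$. Uniform integrability completes the proof of Theorems 1 and 2(b). ∎

## 7. Proof of Theorem 3

We build lanes in which the walk moves in opposite directions. Rare corrections, on a hierarchy of scales, keep it in one lane for longer and longer times. The lanes move randomly, and the large scale corrections are so rare that they hardly affect covariances. The use of hierarchical error correction is in the spirit of Gács [G]. Different counterexamples, with slow mixing, appear in [BZZ] and [BHT].

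*The environment.* Fix an integer $a\ge10$ and put $b=480a+1$. We take $a$ so large that $\beta=\log a/\log b>3\gamma$. For a large integer $T_0$, set
$$w_k=b^k,\qquad T_k=T_0^{\,a^k},\qquad T_{-1}=0 .$$

Let $U_0$ have the Haar distribution on the inverse limit of the groups $\mathbb Z/2w_k\mathbb Z$. Let $U_{t+1}=U_t+s_t$, where the $s_t$ are independent and uniform on $\{-1,0,1\}$. At a site $(t,x)$, the relative coordinate $y=x_1-U_t$ is defined modulo every $2w_k$.

Independently for each $t$ and each $k\ge1$, a *$k$-sweep* begins at time $t$ with probability $\epsilon_k=T_{k-1}^{-1/2}$. It lasts $w_k$ steps. Let $k(t)$ be the highest level of a sweep in progress at time $t$, or $0$ if there is none. It is finite because $\sum w_k\epsilon_k<\infty$.

The *prescribed step* at $(t,x)$ is
$$\big(s_t+\varphi,\ (-1)^y,\ 0,\dots,0\big).$$
Here $\varphi=0$ if $y$ is a multiple of $w_{k(t)}$. Otherwise $\varphi=\pm1$ points toward the nearest such multiple.

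The walk makes the prescribed step with probability $1-\delta$. With probability $\delta$ it makes a *noisy* step, uniform on $\mathcal R$. The constant $\delta\le T_0^{-2}$ is fixed below. Conditions A.1 and A.3 hold.

*Mixing.* Call *$k$-model* the environment with all sweeps above level $k$ removed. Given a gap $\rho$, take the largest $k$ with $w_k\le\rho^{1/3}$. The environment agrees with the $k$-model on $A\cup B$, except with probability at most
$$(|A|+|B|)\sum_{j>k}w_j\epsilon_j\le C(|A|+|B|)\,e^{-c\rho^{\beta/3}}.$$
In the $k$-model, the two sides of the gap are linked only through $U_t$ modulo $2w_k$. This is a lazy walk on a cycle, and after $\rho-1$ steps it is within $Ce^{-c\rho/w_k^2}\le Ce^{-c\rho^{1/3}}$ of uniform. The covariance bound follows.

*Trapping.* In the $k$-model, lift the relative coordinate of the walk to an integer process $y_u$. Its steps are at most $3$. Together with the sweeps in progress, it forms a Markov chain.

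**Lemma 6.** *Let $T_0$ be large and $\delta$ small. In the $k$-model, suppose that $|y_0-y^*|\le w_k/4$ for some $y^*\in w_k\mathbb Z$. Whatever sweeps are in progress at time $0$,*
$$\mathbf P\big(\max_{u\le T_k}|y_u-y^*|\ge w_k/2\big)\le1/T_k,\tag{7.1}$$
$$\mathbf P(y_u\ne y^*)\le1/100\qquad(T_{k-1}\le u\le T_k).\tag{7.2}$$

**Proof.** We induct on $k$. For $k=0$ only noise moves $y$, so both probabilities are at most $\delta T_0\le1/T_0$.

Let $k\ge1$ and $\varrho_u=\mathrm{dist}(y_u,w_k\mathbb Z)$. During a $k$-sweep,
$$\varrho_{u+1}\le\max(\varrho_u+\chi_u,0),$$
where $\chi_u=3$ for a noisy step and $\chi_u=-1$ otherwise. Put $\mu=64\log T_0$, and take $\delta$ so small that $\mathbf Ee^{\mu\chi_u}\le e^{-3\mu/4}$. Since $\varrho\le w_k/2$ always, iteration shows that at the end of a $k$-sweep begun at a nonnegative time,
$$\mathbf E\big[e^{\mu\varrho}\mid\text{sweep times}\big]\le3 .\tag{7.3}$$
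Note also that $e^{-\mu w_k/16}\le T_k^{-4}$. Consider the following events, up to time $T_k$.

1. Some sum of consecutive $\chi_u$ exceeds $w_k/16$. By the maximal inequality this has probability at most $T_k^{-3}$.
2. Some $k$-sweep begun at a nonnegative time ends with $\varrho>w_k/16$. By (7.3) this has probability at most $3T_k^{-3}$.
3. No $k$-sweep begins during some $T_{k-1}$ consecutive steps. This has probability at most $T_k\exp(-T_{k-1}^{1/2})\le T_k^{-2}$.
4. In some stretch of at most $T_{k-1}$ steps free of $k$-sweeps, $y$ moves by more than $w_k/16$.

To bound the last event, note that in such a stretch $y$ follows the $(k-1)$-model. Divide its motion into rounds. In each round, wait until $y$ is within $w_{k-1}/4$ of a point of $w_{k-1}\mathbb Z$, and then until it is at least $w_{k-1}/2$ from that point.

A round moves $y$ by at most $10w_{k-1}$, and $w_k/16\ge30aw_{k-1}$. So $3a$ rounds must be completed. By (7.1) for $k-1$ and the strong Markov property, event 4 has probability at most $T_kT_{k-1}^{-3a}=T_k^{-2}$.

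Suppose that none of the four events occurs. Divide time into maximal periods with, and without, a $k$-sweep in progress. In each period $\varrho$ rises by at most $w_k/16$. Every completed period with a sweep, except possibly an initial one, ends with $\varrho\le w_k/16$. Thus $\varrho\le7w_k/16$ throughout, and the nearest multiple of $w_k$ remains $y^*$. This proves (7.1).

Let $\pi_k$ be the supremum of the probability in (7.2). Consider the last $k$-sweep begun before $u$. It begins at a nonnegative time, and ends at a time $u'$ with $T_{k-2}\le u-u'\le T_{k-1}$, except with probability at most
$$\alpha_k=\exp(-T_{k-1}^{1/2})+(T_{k-2}+w_k)\,\epsilon_k .$$
By (7.1) and (7.3), $|y_{u'}-y^*|\le w_{k-1}/4$, except with a further probability at most $T_k^{-1}+3e^{-\mu w_{k-1}/4}$. Given the times of the $k$-sweeps, the motion on $[u',u]$ is that of the $(k-1)$-model. Hence
$$\pi_k\le\pi_{k-1}+\alpha_k+T_k^{-1}+3e^{-\mu w_{k-1}/4}.$$
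Both $\pi_0$ and the sum of these increments tend to zero as $T_0\to\infty$. This proves (7.2). ∎

*Conclusion.* Let $N_k=T_{k-1}^2$. The environment agrees with the $k$-model on $[0,N_k]$, except with probability at most $\sum_{j>k}(N_k+w_j)\epsilon_j\to0$.

Suppose that $y_0$ is within $w_k/4$ of $y^*\in w_k\mathbb Z$. By (7.2), the second coordinate of the walk satisfies, for large $k$,
$$\mathbf E\Big[\,\big|X^{(2)}_{N_k}/N_k-(-1)^{y^*}\big|\ \Big|\ y_0\Big]\le\tfrac2{100}+3\delta+o(1)\le\tfrac1{10}.$$

Now $y_0$ is uniform modulo $2w_{k+1}$. With probability at least $1/20$, it lies both within $w_k/4$ of an odd multiple of $w_k$ and within $w_{k+1}/4$ of an even multiple of $w_{k+1}$. Since $b$ is odd, the two signs $(-1)^{y^*}$ are then opposite. Therefore
$$\mathbf E\,\big|X^{(2)}_{N_k}/N_k-X^{(2)}_{N_{k+1}}/N_{k+1}\big|\ge\tfrac9{100}$$
for all large $k$. The sequence $X_N/N$ is bounded, so it cannot converge in probability. ∎
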